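# A sharp approximation threshold for Stackelberg shortest paths, and no constant factor for Stackelberg spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** A leader prices $m$ edges of a network, and a single follower then buys a cheapest path or a cheapest spanning tree. The leader's revenue can be approximated within $O(\log m)$, but the known hardness factors were only $2-\varepsilon$ for paths and a small constant for trees. For paths, we prove that approximation within $(\frac12-\varepsilon)\log_2 m$ is NP-hard. This matches the algorithm of Roch, Savard and Marcotte, including the leading constant. For trees, we prove that approximation within any constant factor is NP-hard, which answers a question of Cardinal et al.

## 1. Introduction

An instance of single-follower Stackelberg pricing is a graph with two kinds of edges: *fixed* edges with given nonnegative costs, and $m$ *priceable* edges. Parallel edges are allowed. The leader gives each priceable edge a nonnegative price. The follower buys a feasible edge set of minimum total weight, breaking ties in the leader's favour. The leader's revenue is the total price of the priceable edges bought, and OPT is the maximum revenue.

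Some feasible set is assumed to use only fixed edges. The leader can therefore *withhold* an edge by pricing it above the sum of all fixed costs.

In **StackSP** the feasible sets are the directed $s$–$t$ paths. In **StackMST** they are the spanning trees. Throughout, $\log=\log_2$, $H_k$ is the $k$th harmonic number, and approximation ratios are meant for sufficiently large $m$.

### Previous results

StackSP was introduced by Labbé, Marcotte and Savard [2]. Roch, Savard and Marcotte [3] gave a polynomial-time $(\frac12\log m+1)$-approximation. Joret [6] proved APX-hardness. Briest and Khanna [7] and Chalermsook, Laekhanukit and Nanongkai [8] raised the hardness factor to $2-\varepsilon$. Briest and Khanna asked whether superconstant hardness can be proved, and whether StackSP has a better than logarithmic approximation.

StackMST was introduced by Cardinal et al. [9], who proved APX-hardness and gave a $(1+\ln m)$-approximation. They called the existence of a constant-factor approximation "a central open question".

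To our knowledge, these were the best bounds for both problems. For general feasible sets, a single uniform price gives a logarithmic approximation [4, 5], with ratio $(1+\varepsilon)H_m$ in [4]. Superconstant hardness was known when there are many followers [4].

### New results

**Theorem 1.** For every fixed $\varepsilon\in(0,\frac12)$, it is NP-hard to approximate StackSP within $(\frac12-\varepsilon)\log m$, even on acyclic graphs with polynomially bounded integer costs. Under the Exponential Time Hypothesis (ETH), no polynomial-time algorithm achieves the ratio $\frac12\log m-3\log\log m$.

Thus the algorithm of [3] is optimal up to a factor $1+o(1)$ unless P = NP. The proof is a direct reduction from 3-SAT and does not use the PCP theorem.

**Corollary 2.** The same lower bounds hold when the follower buys an undirected $s$–$t$ path, a perfect matching in a bipartite graph, or a spanning arborescence with a given root. Together with [4], the best polynomial-time ratio for each of these problems is $\Theta(\log m)$ unless P = NP.

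**Theorem 3.** It is NP-hard to approximate StackMST within any constant factor. Moreover, there is a constant $c>0$ such that StackMST has no polynomial-time $(\log m)^c$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog} N})$.

### The idea and its sources

Our starting point is the work of D'Amico-Wong, Gonczarowski, Ma and Parkes [1] on a platform that adds edges to a trading network. There, prices are marginal contributions, so the platform withholds edges that would only create outside options. It can always convert a welfare gain $\Delta W$ from $k$ edges into revenue $\Delta W/H_k$. This harmonic loss is unavoidable in a market where $\ell$ edges create welfare $H_\ell$ but each earns only $1/\ell$ [1, Lemma 4.1, Theorem 5.1, Proposition 5.2].

We turn this loss into a computational gap. We build networks with many scales, each carrying the same surplus. If a given formula is satisfiable, the leader can withhold edges so as to disable the outside options, and she collects from all scales at once. If it is not, the outside options survive every choice she makes.

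Logarithmic gaps against natural relaxations were already known for both problems [3, 9]. Shortcuts between contradictory literals come from [3] and were developed in [6, 7, 8]. The new ingredients are the nested gates of Section 2 and the hierarchy of blocks in Section 3. The two sections are independent, and notation is local to each.

## 2. Shortest paths

Place positions $0,\dots,M$ on a line, and let a hop of length $\ell$ cost $\ell\log\ell$. A path with $k$ equal hops saves $M\log k$ over the direct hop. Yet the follower can skip any one stop at an extra cost of $2M/k$, so tolls at the stops earn at most $2M$ in total. This is the harmonic loss.

We make the long hops between stops usable only through contradictory literals. The difficulty is that the leader may then put those cheap hops into the very path she sells. We handle this by giving hops *ranks*. A path that uses hops of rank $r$ must traverse a further copy of the formula, and this exposes a hop of rank $r+1$.

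**Proposition 4.** Let $\varphi$ be a 3-CNF formula with $n$ variables and clauses in total. Let $L\ge 8$ be an integer and $M=2^L$. In time $\operatorname{poly}(n,M)$ one can build an acyclic StackSP instance with $M\le m\le O(nL^3M)$ and integer costs $O(ML^2)$, such that:

- if $\varphi$ is satisfiable, then $\mathrm{OPT}\ge ML(L-5)$;
- if $\varphi$ is unsatisfiable, then $\mathrm{OPT}\le 2M(L+2)$.

### 2.1 Construction

**Cost functions.** For $1\le\ell\le M$, put $f(\ell)=\lceil L\ell\log\ell\rceil$. Then $f(1)=0$ and $f(M)=ML^2$. Binary entropy is at most 1, so $(a+b)\log(a+b)-a\log a-b\log b\le a+b$. Hence
$$f(a+b)-f(a)-f(b)\le L(a+b)+1. \tag{1}$$

Define
$$g(0)=0,\qquad g(r+1)=g(r)+1+\lfloor g(r)/L^2\rfloor, \tag{2}$$
and let $R$ be the least integer with $g(R)>f(M)$. We have $g(1)=1$ and $g(r+1)\ge(1+L^{-2})g(r)$, so $g$ at least doubles every $L^2$ steps. Therefore $R=O(L^3)$. Also $g(R)\le 2f(M)+1$.

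**Gates.** A *stage* for a set of literals has an entry vertex and an exit vertex. For each literal it has one priceable arc, labelled by that literal, with its own private tail and head. Fixed arcs of cost 0 lead from the entry to each tail and from each head to the exit.

An *assignment gate* is a series composition of stages, one for each variable $v$, with literals $\{v,\neg v\}$. A *clause gate* is a series composition of stages, one for each clause, with the literals of that clause. A path through an assignment gate selects a truth assignment. A path through a clause gate selects one literal from every clause.

**Stations.** Put $s$ at position 0 and $t$ at position $M$. At each position $x\in\{1,\dots,M-1\}$, put a *station*, which is the series composition
$$C_{x,1},\ C_{x,2},\ \dots,\ C_{x,R},\ A_{x,R},\ \dots,\ A_{x,2},\ A_{x,1}.$$
Each $C_{x,r}$ is a clause gate and each $A_{x,r}$ is an assignment gate. The vertex shared by $C_{x,R}$ and $A_{x,R}$ is the *centre* $z_x$.

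**Hops.** All remaining arcs are fixed arcs called *hops*. A hop from position $x$ to position $y>x$ has length $y-x$ and a rank $r$, and it costs $f(y-x)+g(r)$. There are three kinds.

1. *Local hops* have rank 0. For $1\le x\le M-2$, one leads from the last vertex of station $x$ to the first vertex of station $x+1$.
2. *End hops* have rank 0. They are $s\to t$, and $s\to z_x$ and $z_x\to t$ for every station $x$.
3. *Conflict hops* have rank $r\in\{1,\dots,R\}$. Whenever $x<y$ and priceable arcs $a\in A_{x,r}$ and $b\in C_{y,r}$ carry complementary literals, one leads from the head of $a$ to the tail of $b$.

The graph is acyclic and $M\le m\le 3nRM$. The bounds on costs and construction time follow from the definitions.

### 2.2 Satisfiable formulas

Fix a satisfying assignment and withhold every arc labelled by a false literal. In station $x$, give the true arc in the first stage of $A_{x,R}$ the price
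$$p_x=\lfloor L\log\min(x,M-x)\rfloor.$$
Give all other true arcs price 0. Every stage has a true arc.

An $s$–$t$ path that uses a conflict hop must use both priceable arcs defining it, and one of them is withheld. So a path that avoids withheld arcs is either the hop $s\to t$, or has the following form for some $1\le x\le y\le M-1$. It hops from $s$ to $z_x$, follows stations and local hops to $z_y$, and hops to $t$. Its cost is
$$f(x)+\sum_{x\le w<y}p_w+f(M-y).$$

Let $\Pi=\sum_{w=1}^{M-1}p_w$. Since $p_{M-1}=0$, a path with $x=1$ and $y=M-1$ costs $\Pi$, all of which is revenue. It is a shortest path, because
$$\sum_{w<x}p_w\le f(x),\qquad \sum_{w\ge y}p_w\le f(M-y),\qquad \Pi\le f(M).$$

Using $\min(w,M-w)\ge w(M-w)/M$ and $M!\ge(M/e)^M$, we get
$$\sum_{w=1}^{M-1}\log\min(w,M-w)\ \ge\ 2\log\big((M-1)!\big)-(M-1)L\ \ge\ ML-2M\log e-L\ \ge\ M(L-4).$$
Thus $\mathrm{OPT}\ge\Pi\ge ML(L-4)-M\ge ML(L-5)$.

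### 2.3 Unsatisfiable formulas

Fix any prices and any shortest path $P$. Let $P$ visit the positions $0=x_0<x_1<\dots<x_k=M$. Let $h_i$ be its hop from $x_{i-1}$ to $x_i$, with length $\ell_i$ and rank $r_i$. Since $P$ costs no more than the hop $s\to t$,
$$\sum_i\ell_i=M,\qquad \sum_i g(r_i)\le ML^2,\qquad r_i<R\ \text{ for all } i. \tag{3}$$
Hops enter a station at or before its centre and leave at or after it. So $P$ contains the centre of every station it visits.

**Lemma 5.** Let $1\le i\le k-1$ and $r=\max(r_i,r_{i+1})+1$. Some hop of rank at most $r$ leads from a vertex of $P$ at position $x_{i-1}$ to a vertex of $P$ at position $x_{i+1}$.

*Proof.* If $i=1$ or $i=k-1$, an end hop works. Otherwise $x=x_{i-1}$ and $y=x_{i+1}$ are both stations, and each of $h_i,h_{i+1}$ is a local hop or a conflict hop. By (3), $r\le R$.

The path $P$ runs from $z_x$ to the tail of $h_i$. That tail lies in $A_{x,r_i}$, or is the last vertex of the station if $r_i=0$. Since $r>r_i$, the path traverses all of $A_{x,r}$ and selects a truth assignment there.

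Likewise, $P$ runs from the head of $h_{i+1}$ to $z_y$. Since $r>r_{i+1}$, it traverses all of $C_{y,r}$ and selects a literal from every clause.

The selected assignment falsifies some clause. The literal selected from that clause is therefore complementary to a literal selected in $A_{x,r}$. These two arcs of $P$ define a conflict hop of rank $r$. ∎

Let $\rho_i$ be the revenue collected in station $x_i$. The hop of Lemma 5 bypasses a subpath of $P$ that contains $h_i$, $h_{i+1}$ and all arcs of $P$ in station $x_i$. Since $P$ is shortest and all weights are nonnegative,
$$\rho_i+f(\ell_i)+g(r_i)+f(\ell_{i+1})+g(r_{i+1})\le f(\ell_i+\ell_{i+1})+g\big(\max(r_i,r_{i+1})+1\big).$$
By (1) and (2),
$$\rho_i\le L(\ell_i+\ell_{i+1})+2+\frac{g(r_i)+g(r_{i+1})}{L^2}.$$
Sum over $i$, using (3) and $k\le M$. The revenue is at most $2LM+2M+2M=2M(L+2)$. This proves Proposition 4. ∎

### 2.4 Proofs of Theorem 1 and Corollary 2

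*Proof of Theorem 1.* The ratio between the two bounds in Proposition 4 is
$$\frac{L(L-5)}{2(L+2)}>\frac{L-7}{2},$$
while
$$L\le\log m\le L+3\log L+\log n+O(1).$$

First take $L=\lceil\varepsilon^{-1}\log n\rceil$. The reduction runs in polynomial time, and for large $n$,
$$(\tfrac12-\varepsilon)\log m\le(\tfrac12-\varepsilon)(1+\varepsilon+o(1))L<\frac{L-7}{2}.$$
So an approximation within $(\frac12-\varepsilon)\log m$ decides 3-SAT.

Next take $L=\lceil\sqrt n\rceil$. Then $\log m\le L+5\log L+O(1)$, and for large $n$,
$$\tfrac12\log m-3\log\log m\le\tfrac12L-\tfrac12\log L+O(1)<\frac{L-7}{2}.$$
A polynomial-time algorithm with this ratio decides 3-SAT in time $2^{O(\sqrt n)}$. This contradicts ETH, which by the sparsification lemma [16] excludes time $2^{o(n)}$ even when $n$ counts both variables and clauses. ∎

*Proof of Corollary 2.* We transform the instance of Proposition 4 without changing $m$ or OPT.

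*Undirected paths.* Let $\tau$ be a topological numbering of the vertices, and let $W=f(M)+1$. Replace each arc $(u,v)$ by an undirected path of two edges. The first inherits the arc's fixed cost or priceable status. The second has fixed cost $W(\tau(v)-\tau(u))$. An $s$–$t$ path that respects all directions pays exactly $W(\tau(t)-\tau(s))$ for the added edges. Any other path pays at least $2W$ more for them, so it is longer than the direct hop. Hence the shortest paths are unchanged under every pricing.

*Perfect matchings.* Create a vertex $v^{\rm out}$ for each $v\ne t$ and a vertex $v^{\rm in}$ for each $v\ne s$. Turn each arc $(u,v)$ into the edge $u^{\rm out}v^{\rm in}$. For each $v\notin\{s,t\}$, add a fixed edge $v^{\rm out}v^{\rm in}$ of cost 0. Since the digraph is acyclic, perfect matchings correspond bijectively to $s$–$t$ paths, with the same weight and revenue.

*Arborescences.* Use the root $s$, and add fixed arcs of cost 0 from $t$ to every vertex other than $s$ and $t$. Every spanning arborescence contains an original $s$–$t$ path, and every such path extends to an arborescence at no cost. So the minimum arborescences consist of a shortest path together with arcs of weight 0. ∎

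## 3. Spanning trees

As in [9], call fixed edges *red* and priceable edges *blue*. The follower runs Kruskal's algorithm and prefers blue edges in ties.

We build a hierarchy of vertex clusters in which every level offers the same potential revenue. To earn at one level, the leader needs her cheaper edges to leave many separate components among that level's clusters. If the formula is unsatisfiable, all but a few of these components must abandon part of the hierarchy below them. Each part can be abandoned only once, which bounds the total revenue.

**Proposition 6.** There is an absolute constant $b$ with the following property. Given a 3-CNF formula $\varphi$ of size $N\ge2$ and an integer $K\ge2$, one can compute in time $N^{K^b}$ a StackMST instance and an integer $q\ge 2$ such that:

- if $\varphi$ is satisfiable, then $\mathrm{OPT}\ge Kq/4$;
- if $\varphi$ is unsatisfiable, then $\mathrm{OPT}\le4q$.

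### 3.1 Two standard tools

We use the following consequence of the PCP theorem [10] and parallel repetition [11], applied to Feige's 3SAT(5) [12]. See also [8, Section 2].

**Label Cover theorem.** There is a constant $\alpha>0$ with the following property. From $\varphi$ and an integer $r\ge1$, one can build in time $N^{O(r)}$ a bipartite graph with a set of allowed label pairs on each edge. Left vertices have degree $3^r$ and $7^r$ labels. Right vertices have degree $5^r$ and $2^r$ labels. If $\varphi$ is satisfiable, some labelling satisfies every edge. Otherwise, every labelling satisfies at most a fraction $2^{-\alpha r}$ of the edges.

We convert this into a packing problem, using partition gadgets in the style of [12, 13].

**Lemma 7.** From $\varphi$ and $K$, one can build in time $N^{O(\log K)}$ a set $U$ and an indexed family $E$ of $q$-element subsets of $U$, where $2\le q\le K^{O(1)}$, such that:

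1. if $\varphi$ is satisfiable, some subfamily partitions $U$;
2. otherwise, every pairwise disjoint subfamily has at most $|U|/(Kq)$ members;
3. every member has a *twin*, that is, another member with the same elements.

*Proof.* Choose $r=O(\log K)$ with $2^{-\alpha r}\le1/K$. Consider a vertex $v$ of degree $d\in\{3^r,5^r\}$. Identify its incident edges with the elements of the field $\mathbb F_d$. It has at most $d^2$ labels, so we can give its labels $a$ distinct pairs $(\xi_a,\eta_a)\in\mathbb F_d^2$. Let $\Omega_v$ be a private copy of $\mathbb F_d^3$. For an incident edge $\gamma$ and a label $a$, define the plane
$$P(v,\gamma,a)=\{y\in\Omega_v:\ y_1+\xi_ay_2+\eta_ay_3=\gamma\}.$$
For fixed $a$, these $d$ planes partition $\Omega_v$. Planes with different labels intersect, since their linear forms are independent.

Let $U$ be the disjoint union of the sets $\Omega_v$. For each edge $\gamma=uv$ and each allowed pair $(a,a')$, list the set $P(u,\gamma,a)\cup P(v,\gamma,a')$ twice in $E$. Each set has size $q=9^r+25^r$, and the Label Cover instance has exactly $|U|/q$ edges.

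A labelling that satisfies every edge gives a partition of $U$. Conversely, a disjoint subfamily uses at most one label at each vertex, and hence at most one set for each edge. Those labels satisfy all the edges it uses. ∎

The second tool is Margulis's construction of groups without short relations [14].

**Lemma 8.** Given integers $k,G\ge2$, one can construct in time $k^{O(G)}$ a finite group $Z$ and elements $\sigma_1,\dots,\sigma_k$ such that
$$\sigma_{i_1}^{\pm1}\cdots\sigma_{i_\ell}^{\pm1}\ne1$$
for all choices of signs, whenever $1\le\ell\le G$ and consecutive indices are distinct.

*Proof.* By Sanov's theorem [15], the integer matrices
$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
freely generate a free group. Put $\sigma_i=A^iBA^{-i}$. A product as in the statement equals
$$A^{i_1}B^{\pm1}A^{i_2-i_1}B^{\pm1}\cdots B^{\pm1}A^{-i_\ell}.$$
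This is a nonempty reduced word, so it is not the identity matrix.

Each $\sigma_i^{\pm1}$ has maximum absolute row sum at most $27k^2$. The entries of the product therefore have absolute value at most $(27k^2)^G$. So the product is still not the identity modulo $Q=(27k^2)^G+2$. Take $Z=\mathrm{SL}_2(\mathbb Z/Q\mathbb Z)$. ∎

### 3.2 Construction

Take $U,E,q$ from Lemma 7, and order the elements of each $e\in E$ as $e(1),\dots,e(q)$. Set
$$D=Kq^2,\qquad G=Kq.$$
Apply Lemma 8 to obtain a group $Z$ with one element $\sigma_w$ for each nonempty word $w$ of length at most $D$ over the alphabet $E$. Twins count as different letters.

**Points, blocks, links and ports.** At each level $h=0,\dots,D$ we define a set $X_h$ of *points*, each positive or negative, and an indexed family of *blocks*.

- A block $B$ has a word in $E^h$ and two *sides*. These are a $q$-tuple $B^+$ of distinct positive points and a $q$-tuple $B^-$ of distinct negative points.
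- The block has $q^2$ *links* $(B,i,j)$, for $1\le i,j\le q$. The link $(B,i,j)$ joins $B^+(i)$ to $B^-(j)$.
- Each point $x$ owns $q$ *ports* $(x,1),\dots,(x,q)$. The link $(B,i,j)$ *occupies* the positive port $(B^+(i),j)$ and the negative port $(B^-(j),i)$.

Thus the links of a block occupy each port of each of its points exactly once.

Level 0 consists of $2q$ points forming one block, with the empty word. Given level $h$, define
$$X_{h+1}=\{(\pi,z,u):\ \pi\text{ a level-}h\text{ port},\ z\in Z,\ u\in U\}.$$
We say that $(\pi,z,u)$ lies *over* $\pi$. Its parent is the owner of $\pi$, and it inherits that point's sign. A set of the form $\{\pi\}\times\{z\}\times U$ is a *cell*.

Let $\lambda$ be a level-$h$ link with ports $\pi^+,\pi^-$, and let $w$ be the word of its block. For each $e\in E$ and $z\in Z$, create a level-$(h+1)$ block $[\lambda,e,z]$ with word $we$ and sides
$$[\lambda,e,z]^+(i)=(\pi^+,\,z,\,e(i)),\qquad [\lambda,e,z]^-(i)=(\pi^-,\,z\sigma_{we},\,e(i)). \tag{4}$$
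We call $\lambda$ the parent of this block and of its links. Each side lies within one cell. The endpoints of a link lie over the two ports occupied by its parent.

**Lemma 9.** At every level $h\ge1$, distinct blocks that meet a common cell have distinct words.

*Proof.* We use induction on $h$. At level $h-1$, a point and a word determine at most one block. This is trivial at level 0 and follows from the induction hypothesis otherwise.

Suppose $[\lambda,e,z]$ has word $we$ and meets the cell $\{\pi\}\times\{z'\}\times U$. The word determines $w$ and $e$. The block of $\lambda$ has word $w$ and contains the owner of $\pi$, so it is determined. Then $\lambda$ is its unique link occupying $\pi$. Finally, (4) determines $z$ from $z'$ and the sign of $\pi$. ∎

**The instance.** Let $n_h=|X_h|$ and $c_h=1/n_h$ for $0\le h\le D$, and put $c_{D+1}=0$. These costs strictly decrease with $h$. Multiplying them by $n_D$ would make them integers.

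- The vertices are the points of $X_D$.
- The blue edges are the level-$D$ links.
- Any two distinct vertices are joined by a red edge of cost $c_h$, where $h$ is the first level at which their ancestors differ.

Here each point or link counts as its own ancestor. A red edge has cost at most $c_{h+1}$ exactly when its endpoints have the same level-$h$ ancestor.

The level-$h$ ancestor link of a blue edge is its *level-$h$ shadow*. It joins the level-$h$ ancestors of the edge's endpoints. Every link is the shadow of some blue edge.

**Size.** We have $|U|,|E|\le N^{O(\log K)}$ and $|Z|\le|E|^{O(DG)}$. At each level, the number of points is multiplied by $q|Z||U|$ and the number of blocks by $q^2|E||Z|$. So the size and construction time are $N^{O(D^2G\log K)}$, which is at most $N^{K^b}$ for an absolute constant $b$.

### 3.3 Satisfiable formulas

Let $E^*\subseteq E$ partition $U$. Call the level-0 block *chosen*. Call $[\lambda,e,z]$ *chosen* if $\lambda$ is a link of a chosen block and $e\in E^*$.

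The chosen blocks of level $h$ partition $X_h$. Indeed, suppose this holds at level $h$, and consider a point $(\pi,z',u)\in X_{h+1}$. Exactly one link $\lambda$ of a chosen block occupies $\pi$, and exactly one $e\in E^*$ contains $u$. Then (4) gives exactly one $z$ for which $[\lambda,e,z]$ contains the point. In particular, level $h$ has $n_h/(2q)$ chosen blocks.

Fix $1\le h\le D$. A level-$h$ link is a *connector* if its parent is a link of a chosen block and its endpoints lie in different chosen blocks.

Every chosen block $[\lambda,e,z]$ contains an endpoint of a connector. To see this, let $we$ be its word, let $e'$ be the twin of $e$, and take any link of $[\lambda,e',z]$. Its positive endpoint lies in $[\lambda,e,z]$. Its negative endpoint does not, because $\sigma_{we'}\ne\sigma_{we}$ by Lemma 8.

The connectors therefore form a loopless multigraph on the chosen level-$h$ blocks with no isolated vertex. A maximal forest in it has at least $n_h/(4q)$ edges. For each forest edge, pick one blue edge with that shadow. Call the resulting set $F_h$.

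For an edge in $F_h$, the shadows at levels less than $h$ are links of chosen blocks, while the level-$h$ shadow is not. So $F_1,\dots,F_D$ are disjoint. Price each edge of $F_h$ at $c_h$, and withhold all other blue edges.

Now fix $h$, and partition the vertices according to the chosen block containing their level-$h$ ancestor. Every edge of weight less than $c_h$ stays within one class:

- if it is red, its endpoints have the same level-$h$ ancestor;
- if it is blue, it lies in some $F_{h'}$ with $h'>h$, so its level-$h$ shadow is a link of a chosen block.

Since $F_h$ is a forest on the classes, Kruskal's algorithm accepts all of $F_h$. Hence
$$\mathrm{OPT}\ge\sum_{h=1}^D c_h|F_h|\ge\frac D{4q}=\frac{Kq}4.$$

### 3.4 Unsatisfiable formulas

For a set $\Lambda$ of level-$h$ links, let $V(\Lambda)$ be the set of their endpoints. Call $\Lambda$ *closed* if it is nonempty and its links occupy every port of every point in $V(\Lambda)$.

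**Lemma 10.** Let $\varphi$ be unsatisfiable and let $h\ge1$. A family of closed sets of level-$h$ links with pairwise disjoint endpoint sets has at most $2n_h/(Kq)$ members.

*Proof.* At most $n_h/G=n_h/(Kq)$ members have more than $G$ endpoints. We show that for every other member $\Lambda$, the set $V(\Lambda)$ contains an entire side of some block.

Form a multigraph $J$ whose vertices are the cells meeting $V(\Lambda)$. Each block that has a link in $\Lambda$ gives one edge of $J$, joining the cells of its two sides. Then $J$ has no loops, at least one edge, and at most $G$ vertices.

Suppose $J$ has a cycle, possibly of length two. By (4), traversing a block with word $w$ multiplies the cell's $Z$-coordinate on the right by $\sigma_w^{\pm1}$. Going around the cycle gives a product of at most $G$ such factors that equals 1. Consecutive words are distinct by Lemma 9. This contradicts Lemma 8.

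So $J$ is a forest and has a leaf cell. Let $B$ be the block giving its only incident edge, and let $x\in V(\Lambda)$ lie in that cell. Every link of $\Lambda$ at $x$ belongs to $B$. All $q$ ports of $x$ are occupied, so $\Lambda$ contains all $q$ links of $B$ at $x$. Hence $V(\Lambda)$ contains the side of $B$ opposite to $x$.

That side is a copy of a member of $E$ inside one cell. Sides obtained from different members of the family are disjoint. By Lemma 7, each of the $n_h/|U|$ cells contains at most $|U|/(Kq)$ of them. So at most $n_h/(Kq)$ members have at most $G$ endpoints. ∎

Fix any prices and any minimum spanning tree $T$. No edge of $T$ has weight above $c_0$, since the red edges connect the graph. For $0\le h\le D$, let $T_h$ be the set of blue edges of $T$ with price in $(c_{h+1},c_h]$. Then
$$\text{revenue}\le\sum_{h=0}^D\frac{|T_h|}{n_h}. \tag{5}$$

Let $S_h\subseteq X_h$ be the set of level-$h$ ancestors of endpoints of edges in $T_h\cup\dots\cup T_D$, and put $\mu_h=|S_h|/n_h$. Let $\Gamma_h$ be the multigraph on $S_h$ whose edges are the level-$h$ shadows of the edges in $T_{h+1}\cup\dots\cup T_D$. Let $\kappa_h$ be its number of components, counting isolated points.

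**Lemma 11.** For every $h$, we have $|T_h|\le\kappa_h$.

*Proof.* The vertices descending from any one component of $\Gamma_h$ are connected by edges of weight at most $c_{h+1}$. Red edges connect the descendants of each point, and edges of $T_{h+1}\cup\dots\cup T_D$ connect these groups to one another.

Suppose $|T_h|>\kappa_h$. View $T_h$ as a multigraph on the components of $\Gamma_h$. It contains a cycle, possibly a loop. So the endpoints of some $a\in T_h$ are joined by a walk that uses only other edges of $T_h$ and edges of weight at most $c_{h+1}$.

This walk crosses the cut between the two components of $T-a$. A crossing edge is not in $T$, so its weight is at most $c_{h+1}$, which is less than the price of $a$. Exchanging it for $a$ contradicts the minimality of $T$. ∎

Now let $1\le h\le D-1$. Call a component of $\Gamma_h$ *deficient* if one of its points has a port that no edge of $\Gamma_h$ occupies. Let $d_h$ be the number of deficient components. The links of each other component form a closed set, so Lemma 10 gives
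$$\kappa_h\le d_h+\frac{2n_h}{Kq}. \tag{6}$$

Every point of $S_{h+1}$ lies over a port occupied by an edge of $\Gamma_h$. There are at most $q|S_h|-d_h$ such ports, and exactly $n_{h+1}/(qn_h)$ points lie over each. Therefore
$$\mu_{h+1}\le\mu_h-\frac{d_h}{qn_h}. \tag{7}$$

Lemma 11, (6) and (7) give
$$\frac{|T_h|}{n_h}\le q(\mu_h-\mu_{h+1})+\frac2{Kq}\qquad(1\le h\le D-1).$$
For $h=0$ and $h=D$, Lemma 11 gives $|T_h|/n_h\le1$. The sum in (5) now telescopes:
$$\text{revenue}\le 2+q(\mu_1-\mu_D)+\frac{2D}{Kq}\le2+3q\le4q.$$
This proves Proposition 6. ∎

### 3.5 Proof of Theorem 3

The gap in Proposition 6 is $K/16$. For every constant $K$ the reduction runs in polynomial time, which proves the first claim.

For the second claim, take $K=\lceil\log N\rceil$. The reduction runs in quasipolynomial time, and $\log m\le K^{b+1}$. With $c=1/(b+2)$, we have $(\log m)^c<K/16$ for large $N$. A polynomial-time $(\log m)^c$-approximation would therefore decide 3-SAT in quasipolynomial time. ∎

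## 4. What remains open

Theorem 1 determines the approximation threshold of StackSP up to lower-order terms, in the standard model with nonnegative prices. Its proof uses nonnegativity, and we make no claim for the variant with negative tolls. Theorem 3 settles the constant-factor question for StackMST, but leaves a gap between $(\log m)^c$ and the upper bound $1+\ln m$.
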